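\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\NW}{\mathsf{NWLW}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\wo}{<^{w}}

\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{declaration}[theorem]{Declaration}

\title{Models of Determinacy Do Not Diverge\\ below a Woodin Limit of Woodin Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

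\begin{abstract}
We show that any two inner models of $\AD^+$ containing all reals have comparable powersets of reals, unless there is an inner model with a Woodin limit of Woodin cardinals.
Together with a theorem of Woodin, this gives the exact consistency strength of divergent models and confirms a conjecture of Sargsyan.
No mouse capturing hypothesis is used.
\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Statement of the Result}

Kasum and Sargsyan \cite{KS} build models of determinacy from below, one pointclass at a time.
Their construction yields each model of $\AD^++\AD_\R+V=L(\wp(\R))$ that has no hod pair with a measurable limit of Woodin cardinals.
Any construction of this kind arranges its models in one increasing sequence, so it can be exhaustive only as long as the models of determinacy form such a sequence.
Woodin showed that they need not do so forever.
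In this paper we find the exact point at which they can stop.

A \emph{determinacy model} is an inner model of $\AD^+$ which contains all reals, and a \emph{determinacy pointclass} is the powerset of the reals of such a model.
Two determinacy models \emph{diverge} if each has a set of reals which the other lacks.

\begin{main}
Assume $\ZFC$ and suppose that there are divergent determinacy models.
Then there is an inner model with a Woodin cardinal which is a limit of Woodin cardinals.
\end{main}

Woodin proved that divergent models are consistent relative to a Woodin limit of Woodin cardinals (see \cite{Fa,ST,Tr}).
Hence we have the following, which was conjectured in \cite[Section 3.11]{Sa13}.

\begin{corollary}
The following are equiconsistent over $\ZFC$.
\begin{enumerate}
\item[(a)] There are $A,B\subseteq\R$ such that $L(A,\R)$ and $L(B,\R)$ satisfy $\AD^+$, $A\notin L(B,\R)$, and $B\notin L(A,\R)$.
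\item[(b)] There is a Woodin limit of Woodin cardinals.\qed
\end{enumerate}
\end{corollary}

Below this large cardinal, there is just one hierarchy of determinacy models to be built.

\begin{corollary}
Suppose that no inner model has a Woodin limit of Woodin cardinals.
Then the determinacy pointclasses are wellordered by inclusion.
In particular, every sentence which holds in some determinacy model of $V=L(\wp(\R))$ has a least such model.
\end{corollary}
\begin{proof}
The order is linear by the Main Theorem, and a proper inclusion of determinacy pointclasses strictly increases $\Theta$.
\end{proof}

\subsection{Outline of the Proof}

Let $M_0$ and $M_1$ be determinacy models.
From each of them we take a countable coarse mouse which captures a Suslin set of that model (Section \ref{coarse}).
We iterate the two coarse mice against each other so as to line up their backgrounded $L[\vec E]$-constructions, while making a given real generic (Section \ref{runs}).
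This takes place in $V$, since neither model knows the iteration strategy of the other.

At a limit stage $\zeta$, the part which has been lined up has some height $\alpha$.
Suppose that a common level of the two constructions sees that $\alpha$ is not Woodin.
The first witness to this can be read off from either side, and by the zipper lemma it identifies the branch on the other side.
So $M_0$ can carry out this step without knowing the strategy from $M_1$, and conversely.
If there is no such common level, we call $\zeta$ a Woodin stage.
The process is arranged so that $\alpha$ then remains Woodin in the common part forever.

If Woodin stages can always be produced, the common part gives a Woodin limit of Woodin cardinals.
Otherwise there is a position after which each model can simulate the whole process (Section \ref{sim}).
One of the coarse mice is exhausted first, and the model on the opposite side then computes the set which that mouse captures.
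This rules out divergence (Section \ref{synth}).

The main difficulty is that constructions core down, which threatens to erase the Woodin cardinals already obtained.
We avoid this in two ways.
We always work at the \emph{last} common level of the two constructions, and we require background certificates to preserve Woodin cardinals.
Section \ref{constr} shows that the second requirement does not prevent the construction from inheriting Woodinness.

\subsection{History}

Woodin showed that the common part of two divergent models satisfies $\AD_\R$; we will use this result.
Sargsyan \cite{Sa15} obtained a model of $\AD_\R+{}$``$\Theta$ is regular'' from divergent models, and this is what gives the minimal model studied in \cite{KS}.
Sargsyan and Trang \cite{ST} raised the lower bound to the Largest Suslin Axiom, which is the best unconditional bound known to us.
These proofs go through the theory of hod mice.

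The closest earlier result is an unpublished theorem of Sargsyan, announced in \cite[Section 3.11]{Sa13}.
It derives a Woodin limit of Woodin cardinals from divergent models which also satisfy Mouse Capturing and $\theta_0=\Theta$.
We have not seen its proof.
The Main Theorem removes these hypotheses, and its proof uses no hod mice.

Several ingredients come from elsewhere.
Coarse mice and the extender algebra are due to Woodin.
Comparing a construction by iterating its background universe is treated by Schlutzenberg and Steel \cite{SS}.
Identifying branches by $Q$-structures from the common part is standard for fine structural mice, and Steel \cite{St07} uses the absence of Woodin limits of Woodin cardinals for a related purpose.

\subsection{Future Prospects}

We show that there is a unique hierarchy up to a Woodin limit of Woodin cardinals, but we do not give an $L$-like operator which generates all of it.
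In particular, we do not determine where the operator of \cite{KS} stops.
By Woodin's theorem, $\ZFC$ cannot prove that any one increasing sequence lists all determinacy pointclasses, provided that a Woodin limit of Woodin cardinals is consistent.
The natural goal is therefore an operator which lasts exactly as long as the hypothesis of the Main Theorem fails.

\subsection{Some Technical Remarks}

We write $\NW$ for the statement that no inner model has a Woodin limit of Woodin cardinals.
Our reference for $\AD^+$ is \cite{La}.
Premice have Mitchell--Steel indexing, as in \cite{MiS,SSZ,Out}.

\begin{notation}
Let $K$ and $K'$ be premice.
\begin{enumerate}
\item[(a)] $K\|\beta$ is the passive initial segment of $K$ of height $\beta$.
\item[(b)] $\lambda(K)$ is the largest cardinal of $K$ if there is one, and $o(K)$ otherwise.
\item[(c)] $K\preceq K'$ iff $K=K'\|o(K)$ and all cardinals of $K$ are cardinals of $K'$.
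\item[(d)] $K$ is \emph{tidy} iff it is passive and either satisfies $\ZFC^-$ or has no largest cardinal.
\end{enumerate}
\end{notation}

As usual, $\kappa$ is \emph{$A$-strong up to $\alpha$} in a structure if, for each $\beta<\alpha$, the structure has a total extender with critical point $\kappa$ whose ultrapower agrees with it below $\beta$ and moves $A$ correctly below $\beta$.

\begin{definition}
Let $P$ be a passive premouse with no largest cardinal and let $\alpha:=o(P)$.
A set $A\subseteq\alpha$ is an \emph{obstruction} for $P$ iff $A\cap\beta\in P$ for all $\beta<\alpha$ and no $\kappa<\alpha$ is $A$-strong up to $\alpha$ in $P$.
A limit cardinal $\alpha$ of a premouse $K$ is \emph{Woodin in $K$} iff $K$ contains no obstruction for $K\|\alpha$.
\end{definition}

\begin{lemma}\label{LP}
Let $P$ be as above, with $\alpha$ regular in $L[P]$.
Then $V_\alpha^{L[P]}$ is the universe of $P$.
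Hence, if $P$ has unboundedly many Woodin cardinals and $L[P]$ contains no obstruction for $P$, then $\NW$ fails.
\end{lemma}
\begin{proof}
By a Skolem hull argument, each bounded subset of $\alpha$ in $L[P]$ lies in some $L_\gamma[P\|\beta]$ with $\beta,\gamma<\alpha$.
These structures belong to $P$, since $P$ has no largest cardinal.
\end{proof}

\section{Background Constructions}\label{constr}

In the next two definitions we work in $\ZFC$ with a predicate $\wo$ for a wellordering of the universe which refines rank.

\begin{definition}
A short extender $E$ is \emph{nice} iff its length $\sigma$ is inaccessible, $V_\sigma\subseteq\Ult(V,E)$, and $i_E(\wo)$ agrees with $\wo$ on $V_\sigma$.
\end{definition}

\begin{definition}
The \emph{levels} $N_\eta$, for $\eta\leq\Ord$, are defined by recursion.
We start from $V_\omega$ and take the usual $\liminf$ at limits.
If $\eta$ is a limit and some $F$ such that $(N_\eta,F)$ is a premouse has a certificate, then $N_{\eta+1}:=(N_\eta,F)$, and we say that $F$ is \emph{added} to $N_\eta$.
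Otherwise $N_{\eta+1}:=J(\mathfrak C_\omega(N_\eta))$, the rudimentary closure of the core.
We call $N_\Ord$ the \emph{final level}.

A \emph{certificate} for $F$ is a nice extender $E$ with the same critical point $\kappa$ as $F$, whose length is the least inaccessible above $\eta$, and for which the following hold.
\begin{enumerate}
\item[(C1)] $F\rest\nu(F)=E\cap([\nu(F)]^{<\omega}\times N_\eta)$.
\item[(C2)] $N_\kappa=N_\eta\|\kappa$, and $\Ult(V,E)$ has the same levels as $V$ at all indices $\leq\eta$.
\item[(C3)] $N_\eta\preceq i_E(N_\kappa)$, and every Woodin cardinal of $N_\eta$ is Woodin in $i_E(N_\kappa)$.
\end{enumerate}
\end{definition}

The construction is local.
The levels up to an inaccessible $\sigma$ depend only on $V_{\sigma+1}$, and the levels up to a limit $\alpha$ of inaccessibles depend only on $V_\alpha$.

\begin{definition}
A \emph{background} is a transitive model $(W,\in,\wo)$ of $\ZFC$ with unboundedly many inaccessibles, in which the following hold.
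\begin{enumerate}
\item[(F1)] All levels are solid and universal and satisfy condensation. In particular, all levels are defined, and $o(N_\alpha)=\alpha$ when $\alpha$ is inaccessible or $\Ord$.
\item[(F2)] At each $\eta$, at most one $F$ such that $(N_\eta,F)$ is a premouse has a certificate.
\item[(F3)] If $(N_\eta,F)$ is a pseudo-premouse and $F$ has a certificate, then $(N_\eta,F)$ is a premouse.
\end{enumerate}
\end{definition}

Our certificates are certificates in the usual sense, with extra properties.
So (F1)--(F3) follow in the usual way when $W$ is iterable for the trees belonging to $W$.
For (F1), see \cite[Sections 8, 11, 12]{MiS} and \cite{Sch2}.
Property (F2) is the theorem on bicephali, \cite[Theorem 9.2]{MiS} and \cite[Lemma 5.4]{Sch1}.
Property (F3) is the theorem that iterable pseudo-premice satisfy the initial segment condition, \cite[Theorem 10.1]{MiS}, with the corrections of \cite{SSZ}; see also \cite{Sch2}.\footnote{Extenders of superstrong type will not arise. Such an extender would give a measurable $\kappa$ of $W$ such that $N_\kappa$ has a Woodin limit of Woodin cardinals. In our backgrounds $\kappa$ is regular in $L[N_\kappa]$, so this contradicts $\NW$ by Lemma \ref{LP}.}

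The following facts are standard consequences of universality; see \cite[Section 11]{MiS} and \cite[Section 6]{Out}.

\begin{lemma}\label{levels}
In a background, the following hold.
\begin{enumerate}
\item[(a)] Let $\eta<\zeta$ and let $\rho$ be the least projectum of a level with index in $[\eta,\zeta)$. Then $N_\eta$ and $N_\zeta$ agree below $(\rho^+)^{N_\eta}$. Unless $N_\zeta$ is $N_\eta$ with an extender added, $\rho$ is the least ordinal whose powersets in the two levels differ, and $N_\zeta$ has the larger one.
\item[(b)] Let $K$ be tidy. Then $K\preceq N_\zeta$ iff $K=N_\eta$ for some $\eta\leq\zeta$ such that no level with index in $[\eta,\zeta)$ projects below $\lambda(K)$.
\item[(c)] If $C$ is a proper initial segment of $N_\zeta$ and $\rho_\omega(C)$ is a cardinal of $N_\zeta$, then $C$ is the core of a level, and $J(C)$ is a level.
\item[(d)] A limit level is the $\liminf$ of any cofinal subsequence of the earlier levels.\qed
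\end{enumerate}
\end{lemma}

\begin{corollary}\label{last}
Any two backgrounds have a last common level $K$.
Either $K$ is the final level of one of them, or at least one of them adds an extender to $K$ and they do not add the same one.
\end{corollary}
\begin{proof}
By Lemma \ref{levels}(a), the common levels occur in the same order in both backgrounds.
By (d), they are closed under limits.
So there is a last one, and the levels which follow it differ.
\end{proof}

We now check that (C2) and (C3) do not interfere with the inheritance of strength.
The argument is that of \cite[Lemma 11.4]{MiS}.

\begin{proposition}\label{inherit}
Let $W$ be a background and let $\alpha\leq o(W)$ be a limit of inaccessibles with $o(N_\alpha)=\alpha$.
Let $A\subseteq\alpha$ have all its proper initial segments in $N_\alpha$.
Then there is $D\subseteq V_\alpha^W$, definable over $(V_\alpha^W,\in,\wo,A)$, such that every $\kappa$ which is $D$-strong up to $\alpha$ in $W$ is $A$-strong up to $\alpha$ in $N_\alpha$.
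\end{proposition}
\begin{proof}\leavevmode
\begin{enumerate}
\item Let $N:=N_\alpha$.
For $\beta<\alpha$, let $s(\beta)<\alpha$ be the least index from which on the levels up to $\alpha$ agree with $N$ below $\beta$.
Let $D$ code $A$, $\wo$, $N$, $s$ and the sequence of levels below $\alpha$.
Let $\kappa$ be $D$-strong up to $\alpha$.
Then $\kappa$ is closed under $s$, so $N_\kappa=N\|\kappa$.

\item Fix $\beta\in(\kappa,\alpha)$.
Let $G$ be a nice extender with critical point $\kappa$ which moves $D$ correctly up to its length, and whose length exceeds an inaccessible above $\beta^+$ and $s(\beta^+)$.
It suffices to show that $(G\rest\beta)\cap N$ belongs to $N$.

\item We prove the following by induction on the natural lengths $\nu\leq\beta$ of initial segments of $G\cap N$.
If the trivial completion $F$ of $(G\rest\nu)\cap N$ is not of type Z, then it is on the $N$-sequence or an ultrapower away from it, as in the initial segment condition.
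This gives what line 2 requires.
Let $\gamma:=\lh(F)$ and let $k:\Ult(N_\kappa,F)\to i_G(N_\kappa)$ be the factor map.

\item\label{caseone} \textbf{Case I.} $\nu$ is not a generator of $G\cap N$.

Then $k$ is the identity below $\gamma$.
So $N\|\gamma=\Ult(N_\kappa,F)\|\gamma$, and $k$ fixes every cardinal of this premouse.
Thus $N\|\gamma\preceq N$, and by Lemma \ref{levels}(b) it is a level $N_\eta$.
By the elementarity of $k$, each Woodin cardinal of $N_\eta$ is Woodin in $i_G(N_\kappa)$.
Hence the restriction of $G$ to the least inaccessible above $\eta$ is a certificate for $F$.

If $F$ is not of type Z, then $(N_\eta,F)$ is a premouse by the induction hypothesis, so $F$ is added to $N_\eta$ by (F2).
No later level below $\alpha$ projects below $\lambda(N_\eta)$.
So $(N_\eta,F)$ is its own core and is an initial segment of $N$.

\item \textbf{Case II.} $\nu$ is a generator of $G\cap N$.

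Let $F'$ be the trivial completion of $(G\rest(\nu+1))\cap N$ and let $\gamma':=\lh(F')$.
The first paragraph of line \ref{caseone} applies to $F'$.
So $N\|\gamma'$ is a level, and a restriction $E$ of $G$ is a certificate for $F'$ there.

If $F'$ is of type Z, then $\gamma'=\gamma$, and $F$ coheres with $N\|\gamma$ by condensation.
Conditions (C2) and (C3) do not mention the extender being certified, so $E$ is a certificate for $F$.
We conclude as in line \ref{caseone}.

If $F'$ is not of type Z, then $(N\|\gamma',F')$ is a pseudo-premouse by the induction hypothesis.
By (F3) it is a premouse, and its initial segment condition is the required statement about $F$.\qedhere
\end{enumerate}
\end{proof}

\section{Coarse Mice}\label{coarse}

All iteration trees on backgrounds use nice extenders of nondecreasing lengths.
An extender with critical point $\kappa$ is applied to the earliest model from which an extender of length $>\kappa$ was chosen.
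For a tree $\U$ of limit length, $\delta(\U)$ is the supremum of the lengths and $M(\U)$ is the common part model, together with its wellordering.
We use the zipper lemma in the following form.

\begin{theorem}[{\cite[Theorem 2.2]{MaS}}]\label{zipper}
Let $b\neq c$ be cofinal branches of $\U$.
Suppose that $\delta(\U)$ and $D\subseteq M(\U)$ lie in the wellfounded parts of both branch models.
Then some $\kappa$ is $D$-strong up to $\delta(\U)$ in $M(\U)$.\qed
\end{theorem}

A pointclass $\Gamma$, lightface in some real, is \emph{good} if it is $\omega$-parametrized, has the scale property, and is closed under recursive substitution, finite unions and intersections, number quantifiers and $\exists^\R$.
Under $\AD^+$, each Suslin set belongs to a good pointclass \cite{Ja,La}.

Let $T$ be the tree of a $\Gamma$-scale on a universal $\Gamma$ set.
For countable transitive $a$, let $C_\Gamma(a)$ be the powerset of $a$ in $L(T,a)$.
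The relation $b\in C_\Gamma(a)$ is projective in the universal set; see \cite[Section 3]{St16}.

\begin{definition}
A countable transitive $(W,\in,\wo)$ of height $\delta$ is \emph{$\Gamma$-Woodin} iff, in $L(T,W,\wo)$, we have that $W=V_\delta$ and $\delta$ is Woodin.

A countable putative tree $\U$ is \emph{$\Gamma$-guided} iff, for every limit $\zeta<\lh(\U)$, the structure $M(\U\rest\zeta)$ is not $\Gamma$-Woodin, and the $\zeta$-th model is wellfounded and includes $C_\Gamma(M(\U\rest\zeta))$.
\end{definition}

Being $\Gamma$-Woodin depends only on $C_\Gamma(W)$.
By a \emph{formula} we will mean a countable infinitary propositional formula about a real, as in the extender algebra.
For $Y\subseteq\R$, let $Y^*$ be the set of formulas $\varphi$ such that every real satisfying $\varphi$ is in $Y$.

The next proposition is essentially Woodin's theorem on coarse mice.
We state it so that it also covers the largest Suslin pointclass.

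\begin{proposition}\label{exist}
Assume $\AD^++\NW$.
Let $\Gamma$ be good and let $Y,Z\in\Gamma$.
Then there is a countable background $B$, with two further predicates $Y^B$ and $Z^B$, such that the following hold.
\begin{enumerate}
\item[(a)] Every model $B'$ of a $\Gamma$-guided tree on $B$ is a $\Gamma$-Woodin background, with $Y^{B'}=Y^*\cap B'$ and $Z^{B'}=Z^*\cap B'$.
\item[(b)] Every $\Gamma$-guided tree $\U$ on $B$ of limit length has a cofinal branch. If $M(\U)$ is not $\Gamma$-Woodin, exactly one cofinal branch extends $\U$ to a $\Gamma$-guided tree.
\end{enumerate}
\end{proposition}
\begin{proof}\leavevmode
\begin{enumerate}
\item The conclusion is projective in a set of reals coding a universal $\Gamma$ set, its scale, $Y$ and $Z$.
So the existence of a counterexample is a $\Sigma^2_1$ statement.
Under $\AD^+$, a true $\Sigma^2_1$ statement has a $\Delta^2_1$ witness.
We may therefore assume that $\Gamma\subseteq\boldsymbol{\Delta}^2_1$, so that there are good pointclasses containing all sets projective in $\Gamma$.

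\item We apply Woodin's theorem (\cite[Section 10]{DMT}, \cite[Section 7.2]{St23}).
It gives a countable transitive $N\models\ZFC$, a Woodin cardinal $\delta$ of $N$, and a strategy $\Sigma$ for countable trees based on $V_\delta^N$.
The model $N$ is iterable in its own sense for the trees in $V_\delta^N$.
Moreover, for every $\Sigma$-iteration $i:N\to N'$, including the identity:
\begin{itemize}
\item $C_\Gamma(a)\subseteq N'$ for all transitive $a\in V_{i(\delta)+1}^{N'}$;
\item the sets $Y^*\cap V_\delta^N$ and $Z^*\cap V_\delta^N$ belong to $N$, and $i$ sends them to the restrictions of $Y^*$ and $Z^*$ to $V_{i(\delta)}^{N'}$.
\end{itemize}
Let $B$ be $V_\delta^N$ with these two predicates and a wellordering from $N$.
Then (a) holds for all $\Sigma$-iterates of $B$.

\item Let $\U$ be by $\Sigma$, of limit length, with $M(\U)$ not $\Gamma$-Woodin, and let $b:=\Sigma(\U)$.
Then $\delta(\U)<i_b(\delta)$, so $C_\Gamma(M(\U))\subseteq i_b(B)$.
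If another branch model included $C_\Gamma(M(\U))$, then $M(\U)$ would be $\Gamma$-Woodin by Theorem \ref{zipper}.
So all $\Gamma$-guided trees are by $\Sigma$, and (a) and (b) follow.\qedhere
\end{enumerate}
\end{proof}

By locality, if $\U$ is a $\Gamma$-guided tree on $B$ and $M(\U)$ is $\Gamma$-Woodin, then $M(\U)$ is a background.
Proposition \ref{inherit} has the following two consequences.

\begin{corollary}\label{identify}
Let $\U$ be a $\Gamma$-guided tree on $B$ of limit length such that $M(\U)$ is not $\Gamma$-Woodin.
Suppose that the $\delta(\U)$-th level computed in $M(\U)$ has height $\delta(\U)$, and let $A$ be an obstruction for it.
Then at most one cofinal branch of $\U$ has $\delta(\U)$ and $A$ in the wellfounded part of its model.
\end{corollary}
\begin{proof}
If there were two such branches, the set $D$ of Proposition \ref{inherit} would lie in both models.
By Theorem \ref{zipper}, $A$ would not be an obstruction.
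\end{proof}

\begin{corollary}\label{wlw}
If the final level $N$ of a $\Gamma$-Woodin background $W$ has unboundedly many Woodin cardinals, then $\NW$ fails.
\end{corollary}
\begin{proof}
We have $L[N]\subseteq L(T,W,\wo)$, and $o(W)$ is Woodin in the latter model.
By Proposition \ref{inherit}, $L[N]$ contains no obstruction for $N$.
Now apply Lemma \ref{LP}.
\end{proof}

It remains to explain how membership in $Y$ is read off from a coarse mouse.

\begin{definition}
Let $G$ be a nice extender of a background, with critical point $\kappa$ and length $\nu$.
\begin{enumerate}
\item[(a)] $G$ is \emph{admissible} iff $N_\kappa=N_\nu\|\kappa$, $N_\nu\preceq i_G(N_\kappa)$, and the ultrapower has the same levels at all indices $\leq\nu$.
\item[(b)] A real $x$ \emph{violates} $G$ iff the background has a sequence $\vec\varphi=(\varphi_\beta:\beta<\kappa)$ of formulas in $V_\kappa$ such that $i_G(\vec\varphi)_\kappa\in V_\nu$, $x\models i_G(\vec\varphi)_\kappa$, and $x$ satisfies no $\varphi_\beta$.
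\end{enumerate}
\end{definition}

\begin{lemma}\label{answer}
Let $W$ be a $\Gamma$-Woodin background with final level $N$.
Let $\tau<o(W)$, $Y\in\Gamma$ and $x\in Y$.
Suppose that $x$ violates no admissible $G\in W$ with critical point above $\tau$ and $N_{\lh(G)}\trianglelefteq N$.
Then $x$ satisfies a formula in $Y^*\cap W$.
\end{lemma}
\begin{proof}\leavevmode
\begin{enumerate}
\item Let $R:=L(T,W,\wo)$.
The extenders in the hypothesis witness that $o(W)$ is Woodin in $R$.
Consider the extender algebra of $R$ whose axioms say that these extenders are not violated.
It is $o(W)$-c.c., and every real which satisfies the axioms is generic for it (see \cite{Fa} or \cite[Section 7.2]{Out}).

\item Let $S\in R$ be a tree with $p[S]=Y$.
Since $x\in p[S]$ holds in $R[x]$, some $\varphi\in W$ which is true of $x$ forces that the generic real is in $p[S]$.

\item In $R$, take an elementary submodel of a large rank initial segment which contains all these objects and meets $W$ in some $V_\beta^W$ with $\beta<o(W)$.
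Let $\bar R$ and $\bar S$ be the collapses of the submodel and of $S$.
Let $\psi\in W$ be the conjunction of $\varphi$ and all axioms in $V^W_\beta$.

\item Every real satisfying $\psi$ is generic over $\bar R$ below $\varphi$, so it lies in $p[\bar S]\subseteq p[S]$.
Thus $\psi\in Y^*$, and $x\models\psi$.\qedhere
\end{enumerate}
\end{proof}

\section{Description of a Run}\label{runs}

\begin{declaration}\label{decl}
Until the end of Theorem \ref{separation}, we assume $\ZFC+\NW$ and fix the following for $i=0,1$:
\begin{enumerate}
\item[(a)] a determinacy model $M_i$ and a good pointclass $\Gamma_i$ of $M_i$;
\item[(b)] disjoint sets $Y_i,Z_i\in\Gamma_i$;
\item[(c)] a background $B^i$ given by Proposition \ref{exist} in $M_i$, for $\Gamma_i$ and the sets
\[\hat Y_i:=\{\langle u_0,u_1\rangle:u_i\in Y_i\},\qquad \hat Z_i:=\{\langle u_0,u_1\rangle:u_i\in Z_i\}.\]
\end{enumerate}
\end{declaration}

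A \emph{run} consists of padded trees $\U^0$ on $B^0$ and $\U^1$ on $B^1$ of the same length.
Their models at stage $\xi$ are denoted by $B^0_\xi$ and $B^1_\xi$, and $K_\xi$ is the last common level of these models.
We say that side $i$ \emph{moves} at $\xi$ if $\U^i$ uses an extender there.
Each stage also has a real $x_\xi$ and an ordinal $\tau_\xi$, called the threshold.
An extender $G\in B^i_\xi$ is \emph{bad} at $\xi$ if it is admissible, its critical point is above $\tau_\xi$, $x_\xi$ violates it, and the level $N_{\lh(G)}$ of $B^i_\xi$ is an initial segment of $K_\xi$.

\begin{definition}
At stage $\xi$ of a run, the first applicable rule below is followed.
\begin{enumerate}
\item[(R1)] If $K_\xi$ is the final level of $B^i_\xi$ and no extender of $B^i_\xi$ is bad, then the run stops and side $i$ \emph{finishes}.

\item[(R2)] If there is a bad extender, let $\nu$ be the least length of one.
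The first side having a bad extender of length $\nu$ moves by the $\wo$-least such extender.
We set $P_\xi:=K_\xi\|\nu$.

\item[(R3)] Otherwise we set $P_\xi:=K_\xi$.
For each side $i$ which adds an extender $F^i$ to $K_\xi$, let $E^i$ be the $\wo$-least among the certificates for $F^i$ that minimize the image of the critical point.
Each such side moves by $E^i$, with one exception.
Suppose that both sides add extenders and that, for some $j$, the premouse $(K_\xi,F^{1-j})$ is the core of a level of the model which side $j$ would get by this move.
Then only the least such $j$ moves.
\end{enumerate}

At a countable limit $\zeta$, let $P_{<\zeta}:=\bigcup_{\xi<\zeta}P_\xi$ and $\alpha_\zeta:=o(P_{<\zeta})$.
Let $W^i$ be $M(\U^i\rest\zeta)$ if side $i$ moves cofinally often below $\zeta$, and its eventual model otherwise.
\begin{enumerate}
\item[(R4)] If $W^i$ is $\Gamma_i$-Woodin and $P_{<\zeta}$ is its final level, then side $i$ \emph{finishes}, and the run stops with no stage $\zeta$.
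If neither side finishes, each side which moves cofinally often takes its $\Gamma_i$-guided branch.
\end{enumerate}

A limit stage $\zeta$ is a \emph{Woodin stage} iff $\alpha_\zeta$ is Woodin in $K_\zeta$.
The \emph{restart stages} are $0$, the Woodin stages, and the limits of Woodin stages.
At a restart stage $\zeta$, the real $x_\zeta$ is chosen freely and $\tau_\zeta:=\alpha_\zeta$, where $\alpha_0:=0$.
The real and the threshold do not change at other stages.
\end{definition}

In (R3), some side moves by Corollary \ref{last}.
In (R2) we have $\nu<o(K_\xi)$.
Indeed, otherwise $K_\xi$ would have no largest cardinal, so it would be the final level of the other side, and that side would have a shorter bad extender.
So in both cases $P_\xi$ is tidy, $P_\xi\preceq K_\xi$, and $P_\xi$ is a non-final level on both sides.

The next proposition shows that the definition makes sense.
It also shows that the run never has to give up anything it has lined up.

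\begin{proposition}\label{agree}
Both trees of a run use extenders of nondecreasing lengths, and the following hold for countable $\xi<\zeta$.
\begin{enumerate}
\item[(a)] If $\zeta$ is a stage, then $P_\xi$ is a level of $B^i_\zeta$, with the same index as in $B^i_\xi$.
\item[(b)] If $\zeta$ is a stage, then $P_\xi\preceq K_\zeta$. If $P_\zeta$ is defined, then $P_\xi\preceq P_\zeta$.
\item[(c)] Let $\zeta$ be a limit. Then $P_{<\zeta}$ has no largest cardinal. If side $i$ moves cofinally often below $\zeta$, then $\alpha_\zeta=\delta(\U^i\rest\zeta)$ and $P_{<\zeta}$ is the $\alpha_\zeta$-th level computed in $M(\U^i\rest\zeta)$. If $\zeta$ is a stage, then $P_{<\zeta}\preceq K_\zeta$ and $\alpha_\zeta<o(K_\zeta)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We argue by induction on $\zeta$.
\begin{enumerate}
\item The length of an extender used at $\xi$ is the index of $P_\xi$ under (R2), and the least inaccessible above that index under (R3).
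The indices are nondecreasing by (a) and (b), and they are inaccessible only under (R2).
So the lengths are nondecreasing.

\item\label{crit} Suppose that $E$ is used at $\xi<\zeta$, has critical point $\kappa$, and is applied to $B^i_\gamma$.
Then $N_\kappa\preceq P_\xi$, by (C2) or admissibility.
The extender used at $\gamma$ has length above $\kappa$, so $\kappa$ is at most the index of $P_\gamma$.
By Lemma \ref{levels}(b), $N_\kappa\preceq P_\gamma$.
Moreover, $B^i_{\xi+1}$ agrees with $\Ult(B^i_\xi,E)$ up to $i_E(\kappa)$.
So $P_\xi$ keeps its index in $B^i_{\xi+1}$, and $P_\xi\preceq i_E(N_\kappa)$.
This gives (a) for successor $\zeta$.

\item Let $\zeta$ be a limit and let side $i$ move cofinally often; at least one side does.
By Proposition \ref{exist}(b), $\U^i\rest\zeta$ has a cofinal branch.
The critical points $\kappa$ along it are cofinal in $\delta(\U^i\rest\zeta)$, and $N_\kappa\preceq P_\gamma$ as in line \ref{crit}.
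Also, $o(P_\xi)$ is at most the length of the extender used at $\xi$.
This gives the first two assertions of (c), and (a) follows.
On a side which eventually does not move, $P_{<\zeta}$ is a level by Lemma \ref{levels}(d).

\item For a tidy level $K$ with largest cardinal $\rho$, consider the first level from $K$ on whose projectum is at most $\rho$.
If this level exists and its projectum equals $\rho$, let $C(K)$ be its core.
Otherwise $C(K)$ is undefined.
We write $C^i_\xi(K)$ for this object as computed in $B^i_\xi$.

\item\label{nocore} \textbf{Claim.} Suppose that $K$ is tidy with largest cardinal $\rho$, and that for some $s<\zeta$ we have $K\preceq P_s$ with $o(K)$ a cardinal of $P_s$.
Then $C^0_\zeta(K)$ and $C^1_\zeta(K)$ are not both defined and equal.

\emph{Proof.} Take $s$ least.
If $C^0_s(K)=C^1_s(K)=C$, then $J(C)$ is a common level at stage $s$.
It has more subsets of $\rho$ than $K_s$, and the same subsets of smaller ordinals.
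So it is later than $K_s$, which is impossible.
It therefore suffices to show, by induction on $\xi\in[s,\zeta]$, that $C^i_\xi(K)$ is either undefined or equal to $C^i_s(K)$.

Let $B^i_{\xi+1}=\Ult(B^i_\gamma,E)$ and let $\kappa$ be the critical point of $E$.
Suppose first that $\kappa>o(K)$.
By line \ref{crit}, $o(K)$ is a cardinal of $P_\gamma$, so $\gamma\geq s$.
The embedding $i_E$ fixes $K$ and $C^i_\gamma(K)$, as these have size $\rho$.
So the induction hypothesis at $\gamma$ suffices.

Otherwise $\kappa\leq\rho$.
As $P_\xi\preceq i_E(N_\kappa)$, no level of $B^i_{\xi+1}$ between $K$ and $i_E(N_\kappa)$ projects to $\rho$ or below.
Consider the first level from $i_E(N_\kappa)$ on which projects below $i_E(\kappa)$, if there is one.
Its projectum is in the range of $i_E$, and so is less than $\kappa$.
Thus $C^i_{\xi+1}(K)$ is undefined.

At limits, we use that a tail of the branch has critical points above $o(K)$.
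This proves the claim.

\item We show that $P_\xi\preceq K_\zeta$.
By (a), $K_\zeta$ is not earlier than $P_\xi$.
If $P_\xi\not\preceq K_\zeta$, then the least projectum $\rho$ of a level between them is below $\lambda(P_\xi)$.
By Lemma \ref{levels}(a), $\rho$ is the same on both sides.
Let $K:=P_\xi\|(\rho^+)^{P_\xi}$.
On each side, $C^i_\zeta(K)$ is the shortest initial segment of $K_\zeta$ which has height at least $o(K)$ and projects to $\rho$.
This contradicts Claim \ref{nocore}.

\item We show that $P_\xi\preceq P_\zeta$.
This is clear under (R3).
Suppose that (R2) uses $G$ on side $i$ at $\zeta$, with $\nu:=\lh(G)<o(P_\xi)$.
There is no restart stage in $(\xi,\zeta]$, since otherwise $\tau_\zeta\geq o(P_\xi)$.
The models $B^i_\xi$ and $B^i_\zeta$ agree beyond rank $\nu+1$.
So $G$ was already bad at $\xi$, whence $o(P_\xi)\leq\nu$.
This is a contradiction.

\item Finally, let $\zeta$ be a limit stage.
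By (b), $P_{<\zeta}\preceq K_\zeta$.
Since no side finishes, $P_{<\zeta}$ is a non-final level on both sides.
It has no largest cardinal, so no extender is added to it, and the next level is common too.
Hence $\alpha_\zeta<o(K_\zeta)$.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{persist}
If $\zeta$ is a Woodin stage, then $\alpha_\zeta$ is Woodin in $P_\xi$ for all $\xi\geq\zeta$.
\end{lemma}
\begin{proof}
Let $\alpha:=\alpha_\zeta$.
Since $\tau_\zeta=\alpha$, we have $\alpha<o(P_\zeta)$, so the claim holds for $\xi=\zeta$.
Once $\alpha<\lambda(P_\xi)$, the powerset of $\alpha$ does not change any more.
By Proposition \ref{agree}(c), this happens after finitely many steps.

So suppose that $\alpha=\lambda(P_\xi)$ is Woodin in $P_\xi$.
Then (R3) applies at $\xi$, and some side moves by a certificate $E$ with critical point $\kappa\leq\alpha$.
By (C3), $\alpha$ is Woodin in $i_E(N_\kappa)$.
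On that side, no level between $P_\xi$ and $K_{\xi+1}$ projects below $\alpha$.
As in the proof of Claim \ref{nocore}, the first level from $i_E(N_\kappa)$ on to project below $i_E(\kappa)$ would project below $\kappa$.
So all subsets of $\alpha$ in $K_{\xi+1}$ belong to $i_E(N_\kappa)$, and $\alpha$ is Woodin in $P_{\xi+1}$.
\end{proof}

\begin{lemma}\label{gone}
Suppose that (R3) applies at $\xi$ and side $i$ moves by a certificate for $F^i$.
Then $o(K_\xi)<o(K_{\xi+1})$, and $F^i$ is not on the sequence of any later $P_\zeta$.
\end{lemma}
\begin{proof}\leavevmode
\begin{enumerate}
\item Let $K:=K_\xi$.
A side which moves by $E$ adds no extender to $K$ at stage $\xi+1$.
Indeed, a certificate $E'$ in the new model would also be a certificate in the old one, and by (F2) it would certify the same extender.
Since $E'$ belongs to the ultrapower by $E$, it has a smaller image of the critical point.
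This contradicts the choice of $E$.

\item If the exception in (R3) does not apply, then $J(K)$ is a common level at $\xi+1$.
If it applies with $j$, then $(K,F^{1-j})$ is sound, and $J((K,F^{1-j}))$ is a common level at $\xi+1$.
In both cases $K_{\xi+1}$ is later than $K$.
It is passive and $K\preceq K_{\xi+1}$, so it is taller than $K$.

\item By Proposition \ref{agree}(b), it remains to refute that $C:=(K,F^i)$ is an initial segment of $K_{\xi+1}$.
If it is, then it projects to $\lambda(K)$.
By Lemma \ref{levels}(c), it is then the core of a level of $B^{1-i}_{\xi+1}$.
In particular $C$ is sound, so $J(C)$ is a level of $B^i_\xi$.

\item If side $1-i$ does not move at $\xi$, then $J(C)$ is a common level at $\xi$ which is later than $K$.
If both sides move, then the exception in (R3) should have been applied.
Both are contradictions.\qedhere
\end{enumerate}
\end{proof}

In a run of length $\omega_1$, the premouse $P:=\bigcup_{\xi<\omega_1}P_\xi$ has height $\omega_1$.
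All models are countable, so both sides move uncountably often.

\begin{proposition}\label{nobranch}
There is no run of length $\omega_1$ in which both trees have cofinal branches.
\end{proposition}
\begin{proof}\leavevmode
\begin{enumerate}
\item Suppose that $b^0$ and $b^1$ are such branches.
Let $\pi:H\to H_\chi$ be elementary, where $\chi$ is large, $H$ is countable and transitive, and the run and the branches are in the range.
Let $\alpha$ be the critical point of $\pi$.
As usual, $\alpha\in b^i$, $\alpha_\alpha=\alpha$, and $\pi\rest B^i_\alpha$ is the embedding along $b^i$.
Let $E^i$ be the first extender applied along $b^i$ from $\alpha$ on, and let $\xi_i$ be the stage at which it is used.
Then $E^i$ has critical point $\alpha$ and is derived from $\pi$.

\item Suppose that $E^i$ is used under (R2), with real $x$ and witness $\vec\varphi$.
Then $\tau_{\xi_i}<\alpha$, so $x$ was chosen before stage $\alpha$ and belongs to $H$.
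We have $x\models\pi(\vec\varphi)_\alpha$.
By elementarity, $x\models\varphi_\beta$ for some $\beta<\alpha$.
This is a contradiction.

\item So each $E^i$ certifies an extender $F^i$ added to $K_{\xi_i}$.
Both $F^0$ and $F^1$ measure exactly the subsets of $\alpha$ in $P$, and each $F^i\rest\nu(F^i)$ is derived from $\pi$.

\item If $\nu(F^0)=\nu(F^1)$, then $F^0=F^1$.
By Lemma \ref{gone}, $\xi_0=\xi_1$.
But the two sides do not add the same extender to their last common level.

\item So we may assume that $\nu(F^0)<\nu(F^1)$.
Then $F^0$ is the trivial completion of a proper initial segment of $F^1$, and it is not of type Z.
The ordinal $\nu(F^0)$ is either a successor or equal to $\lambda(K_{\xi_0})$, which is a cardinal of $P$.
In either case no extender of $P$ is indexed there.
By the initial segment condition, $F^0$ is on the sequence of $K_{\xi_1}$, and hence on that of $P$.
This contradicts Lemma \ref{gone}.\qedhere
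\end{enumerate}
\end{proof}

\section{Simulation}\label{sim}

\begin{definition}
A \emph{position} is a countable run whose last stage is a restart stage at which the real has not yet been chosen.
Given a position $p$ and a real $x$, the \emph{round} from $(p,x)$ is the continuation of $p$ with the real $x$, carried on until it stops, reaches another Woodin stage, or has length $\omega_1$.
A position $p$ is \emph{quiet} iff no round from $p$ reaches another Woodin stage.
\end{definition}

\begin{proposition}\label{quiet}
There is a quiet position.
\end{proposition}
\begin{proof}\leavevmode
\begin{enumerate}
\item Assume not.
We build a run by choosing, at each restart stage, a real whose round reaches another Woodin stage.

\item Let $\zeta$ be a countable limit of Woodin stages.
By Lemma \ref{persist}, $P_{<\zeta}$ has unboundedly many Woodin cardinals.
By Corollary \ref{wlw}, neither side finishes at $\zeta$.
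So we reach a position again.

\item We obtain a run of length $\omega_1$ whose common part $P$ has unboundedly many Woodin cardinals.
By Lemma \ref{LP} and $\NW$, there is an obstruction $A\in L[P]$ for $P$.

\item Let $\pi:H\to H_\chi$ be elementary, with $H$ countable and transitive and with $A$ and the run in the range.
Let $\alpha$ be the critical point and let $\bar A:=A\cap\alpha\in H$.
Then $\bar A$ is an obstruction for $P\|\alpha=P_{<\alpha}$.
It lies in $L_\gamma[P\|\alpha]$ for some countable $\gamma$, so $\bar A\in P$.

\item Stage $\alpha$ is a restart stage, so all extenders used from $\alpha$ on have length above $\alpha$.
Hence $\bar A\in B^i_\alpha$ for both $i$.
By Corollary \ref{identify}, the branch taken at $\alpha$ is the only cofinal branch of $\U^i\rest\alpha$ having $\alpha$ and $\bar A$ in the wellfounded part of its model.

\item This property of a branch is $\Sigma^1_1$ in codes for $\U^i\rest\alpha$ and $\bar A$.
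So the branch belongs to every $\mathrm{Col}(\omega,\alpha)$-generic extension of $H$, and therefore to $H$.
By elementarity, $\U^0$ and $\U^1$ both have cofinal branches.
This contradicts Proposition \ref{nobranch}.\qedhere
\end{enumerate}
\end{proof}

\begin{declaration}
We fix a quiet position $p$.
\end{declaration}

Rules (R1)--(R3) refer only to the countable structures at hand.
The pointclasses enter only through (R4).
We now replace (R4) by a rule which mentions just one of them.

\begin{definition}
Let $j\in\{0,1\}$ and let $\zeta$ be a limit.
Consider the levels of $B^j_\zeta$ from $P_{<\zeta}$ on, up to and including the first one which projects below $\alpha_\zeta$.
If one of them contains an obstruction for $P_{<\zeta}$, take the first such level.
The \emph{guide} $A^j_\zeta$ is the least obstruction in the canonical wellordering of that level.

A \emph{$j$-simulation} for $x$ is a countable continuation of $p$, with wellfounded models, which keeps the real $x$ and the threshold of $p$ throughout.
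It follows (R1)--(R3), and at each new limit stage $\zeta$ it satisfies the following.
\begin{enumerate}
\item[(a)] Side $j$ does not finish in the sense of (R4), and $\U^j$ remains $\Gamma_j$-guided.
\item[(b)] If side $1-j$ moves cofinally often below $\zeta$, then $A^j_\zeta$ exists and belongs to $B^{1-j}_\zeta$.
\end{enumerate}
\end{definition}

The set of pairs $(x,s)$ such that $s$ is a $j$-simulation for $x$ is projective in a universal $\Gamma_j$ set and a real coding $p$.
In particular, it belongs to $M_j$.

\begin{lemma}\label{faithful}
Let $x\in\R$ and $j\in\{0,1\}$.
Every countable initial segment of the round from $(p,x)$ is a $j$-simulation for $x$.
Every $j$-simulation for $x$ either is an initial segment of the round or properly extends it.
In the second case, side $1-j$ finishes in the round.
\end{lemma}
\begin{proof}\leavevmode
\begin{enumerate}
\item Let $\zeta$ be a new limit stage of the round.
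Since $p$ is quiet, $K_\zeta$ contains an obstruction for $P_{<\zeta}$.
Let $A$ be the least one in the canonical wellordering of $K_\zeta$.

\item On side $j$, no level between $P_{<\zeta}$ and $K_\zeta$ projects below $\alpha_\zeta$.
So each of these levels agrees with $K_\zeta$ below its own $\alpha_\zeta^+$.
It follows that $A^j_\zeta=A$.
Since $K_\zeta$ is also a level of the other side, $A\in B^{1-j}_\zeta$.
This proves the first assertion.

\item Suppose that a simulation agrees with the round below $\zeta$, and that both have a stage $\zeta$.
If $\zeta$ is a successor, they agree at $\zeta$, since (R1)--(R3) are deterministic.
If $\zeta$ is a limit, they agree on side $j$ by Proposition \ref{exist}(b).
So they have the same guide, and they agree on side $1-j$ by Corollary \ref{identify}.

\item If the round stops under (R1), or because side $j$ finishes under (R4), then no simulation goes further.
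This proves the remaining assertions.\qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{ends}
Let $x\in\R$.
The round from $(p,x)$ is countable, and some side finishes in it.
Suppose that side $i$ finishes and $x\in\hat Y_i$.
Then some model of side $i$ in the round contains a formula from $\hat Y_i^*$ which is true of $x$.
The same holds with $\hat Z_i$ in place of $\hat Y_i$.
\end{proposition}
\begin{proof}\leavevmode
\begin{enumerate}
\item Suppose that the round has length $\omega_1$.
By Lemma \ref{faithful}, it is the union of all $0$-simulations for $x$, so it belongs to $M_0$.
In $M_0$, the cardinal $\omega_1$ is measurable, so both trees have cofinal branches.
This contradicts Proposition \ref{nobranch}.

\item If side $i$ finishes under (R1), we apply Lemma \ref{answer} to its last model.

\item Suppose that side $i$ finishes under (R4) at $\zeta$.
We claim that Lemma \ref{answer} applies to $W^i$, with the threshold of $p$.
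Indeed, an extender $G$ contradicting its hypothesis would be bad at all sufficiently large $\xi<\zeta$.
Then $o(P_\xi)\leq\lh(G)<\alpha_\zeta$ for all such $\xi$, which is absurd.
The formula given by the lemma lies in $B^i_\xi$ for all sufficiently large $\xi<\zeta$.\qedhere
\end{enumerate}
\end{proof}

\section{Synthesis}\label{synth}

We first show that one of the two models separates the pair of sets chosen in the other.

\begin{theorem}\label{separation}
Under the assumptions of Declaration \ref{decl}, there are $j\in\{0,1\}$ and $S\in M_j$ such that $Y_{1-j}\subseteq S$ and $S\cap Z_{1-j}=\emptyset$.
\end{theorem}
\begin{proof}\leavevmode
\begin{enumerate}
\item By Proposition \ref{ends}, at least one of the following holds.
\begin{itemize}
\item For every $u_1$ there is $u_0$ such that side $1$ finishes in the round from $(p,\langle u_0,u_1\rangle)$.
\item There is $u_1$ such that, for every $u_0$, side $0$ finishes in that round.
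\end{itemize}
The second alternative implies the first with the sides exchanged.
The rest of the argument is symmetric, so we assume the first alternative and take $j:=0$.

\item A model of side $1$ carries two predicates, which are the images of the two predicates of $B^1$.
We say that it \emph{accepts} $x$ if $x$ satisfies a formula in the first predicate, and \emph{rejects} $x$ if $x$ satisfies a formula in the second.
By Proposition \ref{exist}(a), a model from the round accepts only members of $\hat Y_1$ and rejects only members of $\hat Z_1$.

\item Let $S$ consist of all $u_1$ for which there are $u_0$ and a $0$-simulation for $x:=\langle u_0,u_1\rangle$ in which some model of side $1$ accepts $x$, while no earlier one rejects $x$.
Then $S\in M_0$.

\item Let $u_1\in Y_1$, and choose $u_0$ so that side $1$ finishes.
By Proposition \ref{ends}, some model in the round accepts $x$, and none rejects it.
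The round is a $0$-simulation, so $u_1\in S$.

\item Let $u_1\in Z_1$, and let $u_0$ be arbitrary.
No model in the round accepts $x$.
If a $0$-simulation properly extends the round, then side $1$ finishes by Lemma \ref{faithful}.
By Proposition \ref{ends}, some model in the round then rejects $x$.
So $u_1\notin S$.\qedhere
\end{enumerate}
\end{proof}

Separation is enough to recover a Suslin set, because we can apply it to the comparison relations of a norm.

\begin{theorem}\label{suslin}
Assume $\ZFC+\NW$.
For $i=0,1$, let $M_i$ be a determinacy model and let $A_i$ be Suslin in $M_i$.
Then $A_0\in M_1$ or $A_1\in M_0$.
\end{theorem}
\begin{proof}\leavevmode
\begin{enumerate}
\item In $M_i$, choose a good pointclass $\Gamma_i$ containing $A_i$, and a $\Gamma_i$-norm $\phi_i$ from $A_i$ onto an ordinal $\gamma_i$.
Let $\phi_i(y):=\infty$ for $y\notin A_i$.
The sets
\begin{align*}
Y_i&:=\{\langle z,y\rangle:z\in A_i\text{ and }\phi_i(z)<\phi_i(y)\},\\
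Z_i&:=\{\langle z,y\rangle:y\in A_i\text{ and }\phi_i(y)\leq\phi_i(z)\}
\end{align*}
are disjoint and belong to $\Gamma_i$.
By Theorem \ref{separation} and symmetry, we may assume that some $S\in M_0$ includes $Y_1$ and is disjoint from $Z_1$.

\item Let $S_y:=\{z:\langle z,y\rangle\in S\}$.
If $y\in A_1$, then $S_y=\{z:\phi_1(z)<\phi_1(y)\}$.
If $y\notin A_1$, then $S_y\supseteq A_1$.

\item In $M_0$, define by recursion on $\beta<\gamma_1$
\[D_\beta:=\Bigl\{y:S_y=\bigcup_{\beta'<\beta}D_{\beta'}\Bigr\}.\]
By induction and line 2, $D_\beta=\{y:\phi_1(y)=\beta\}$.
So $A_1=\bigcup_{\beta<\gamma_1}D_\beta$ belongs to $M_0$.\qedhere
\end{enumerate}
\end{proof}

The last ingredient is Woodin's theorem on the common part, for which see \cite[Section 1]{Tr} and \cite{ST}.
If $M_0$ and $M_1$ diverge and $\Delta:=\wp(\R)\cap M_0\cap M_1$, then $\Delta=\wp(\R)\cap L(\Delta)$ and $L(\Delta)\models\AD_\R$.

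\begin{proof}[Proof of the Main Theorem]
Suppose that $M_0$ and $M_1$ diverge and that $\NW$ holds.
Let $\Delta$ be as above and let $\theta:=\Theta^{L(\Delta)}$.
The model $L(\Delta)$ satisfies $\AD^++\AD_\R$, so all its sets of reals are Suslin there.
Hence, in each $M_i$, the ordinal $\theta$ is a limit of Suslin cardinals and is less than $\Theta$.

Under $\AD^+$, the Suslin cardinals are closed below $\Theta$.
So $M_i$ has a set $A_i$ which is $\theta$-Suslin but not $\kappa$-Suslin for any $\kappa<\theta$.
Neither $A_0$ nor $A_1$ belongs to $\Delta$.
Thus $A_0\notin M_1$ and $A_1\notin M_0$, which contradicts Theorem \ref{suslin}.
\end{proof}

\begin{thebibliography}{MiS94}

\bibitem[Fa20]{Fa} I.~Farah, The extender algebra and $\Sigma^2_1$-absoluteness, in \emph{Large Cardinals, Determinacy and Other Topics: The Cabal Seminar, Volume IV}, Cambridge University Press, 2020.

\bibitem[Ja10]{Ja} S.~Jackson, Structural consequences of AD, in \emph{Handbook of Set Theory}, Springer, 2010.

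\bibitem[KS24]{KS} O.~Kasum and G.~Sargsyan, Building models of determinacy from below, arXiv:2409.07156.

\bibitem[La23]{La} P.~B.~Larson, \emph{Extensions of the Axiom of Determinacy}, American Mathematical Society, 2023.

\bibitem[MaS94]{MaS} D.~A.~Martin and J.~R.~Steel, Iteration trees, \emph{J. Amer. Math. Soc.} 7 (1994), 1--73.

\bibitem[MiS94]{MiS} W.~J.~Mitchell and J.~R.~Steel, \emph{Fine Structure and Iteration Trees}, Lecture Notes in Logic 3, Springer, 1994.

\bibitem[Sa13]{Sa13} G.~Sargsyan, Descriptive inner model theory, \emph{Bull. Symb. Logic} 19 (2013), 1--55.

\bibitem[Sa15]{Sa15} G.~Sargsyan, Hod mice and the Mouse Set Conjecture, \emph{Mem. Amer. Math. Soc.} 236 (2015).

\bibitem[ST21]{ST} G.~Sargsyan and N.~Trang, \emph{The Largest Suslin Axiom}, arXiv:2112.04396.

\bibitem[SSZ02]{SSZ} R.~Schindler, J.~R.~Steel and M.~Zeman, Deconstructing inner model theory, \emph{J. Symb. Logic} 67 (2002), 721--736.

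\bibitem[Sc14]{Sch1} F.~Schlutzenberg, The definability of $\mathbb E$ in self-iterable mice, arXiv:1412.0085.

\bibitem[Sc20]{Sch2} F.~Schlutzenberg, Fine structure from normal iterability, arXiv:2011.10037.

\bibitem[SS13]{SS} F.~Schlutzenberg and J.~R.~Steel, Comparison of fine structural mice via coarse iteration, arXiv:1309.6363.

\bibitem[St07]{St07} J.~R.~Steel, Local $K^c$ constructions, \emph{J. Symb. Logic} 72 (2007), 721--737.

\bibitem[St09]{DMT} J.~R.~Steel, The derived model theorem, in \emph{Logic Colloquium 2006}, Cambridge University Press, 2009.

\bibitem[St10]{Out} J.~R.~Steel, An outline of inner model theory, in \emph{Handbook of Set Theory}, Springer, 2010.

\bibitem[St16]{St16} J.~R.~Steel, A theorem of Woodin on mouse sets, in \emph{Ordinal Definability and Recursion Theory: The Cabal Seminar, Volume III}, Cambridge University Press, 2016.

\bibitem[St23]{St23} J.~R.~Steel, \emph{A Comparison Process for Mouse Pairs}, Lecture Notes in Logic 51, Cambridge University Press, 2023.

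\bibitem[Tr23]{Tr} N.~Trang, Divergent models with the failure of the Continuum Hypothesis, \emph{J. Symb. Logic}, published online 2023.

\end{thebibliography}
\end{document}
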